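\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}

\title{Hydrodynamic limit of the multi-species TASEP\\ with species-dependent rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Euler-scale hydrodynamic limit of the multi-species TASEP in which
species $i$ overtakes species $j<i$ at rate $a_i-b_j$. The result holds for any
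number of species, for all times, including after shocks form, and for every
measurable initial profile whose densities are bounded away from zero. The
limiting height functions are given by a system of Hopf--Lax formulas. Their
gradient solves a Temple class system of conservation laws and satisfies an
Oleinik inequality. For the two--TASEP with arbitrary rates $\alpha,\beta$, this
establishes the hydrodynamic equations and the Riemann solutions that Cantini
and Zahra obtained by assuming local stationarity. The proof rests on one
observable, the expected maximum of a random walk read off the configuration.
\end{abstract}

\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) is a basic lattice model
of driven transport. At large scales its density follows the entropy solution of
the Burgers equation \cite{Rost,Rez}, and its height function obeys a Hopf--Lax
formula \cite{Sep}. These results rely on a monotone coupling, which is in
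general lost when species with different rates share the lattice.

The simplest such model is the two--TASEP \cite{Derrida,Mallick}, a case of the
AHR model \cite{AHR}. Its moves are
\begin{equation}\label{two}
\bullet\,\ast\xrightarrow{\ \beta\ }\ast\,\bullet,\qquad
\ast\,\circ\xrightarrow{\ \alpha\ }\circ\,\ast,\qquad
\bullet\,\circ\xrightarrow{\ 1\ }\circ\,\bullet .
\end{equation}
Cantini computed its stationary currents by Bethe ansatz \cite{C08}. From these
currents, Cantini and Zahra \cite{CZ22}, \cite[Ch.~2]{Zahra} wrote down a pair of
conservation laws, showed that it is of Temple class \cite{Temple}, and solved
its Riemann problem. They took the convergence of the particle system to these
equations as a working hypothesis and tested it by simulation. Later work on open
boundaries \cite{CZ23} builds on the same hypothesis.

Rigorous results are restricted to special rates. For $\alpha=\beta=1$, merging
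species reduces the model to two ordinary TASEPs. For models with product
invariant measures, which here means $\alpha+\beta=1$, the relative entropy
method applies as long as the solution is smooth \cite{TV}. The closest result
with shocks is due to Fritz and T\'oth \cite{FT}. They take
$\alpha=\beta=\frac12$, add a symmetric exchange whose rate diverges with the
size of the system, and prove that limit points are entropy solutions of the
Leroux system. They leave open the uniqueness of the limit and an Oleinik-type
bound. For more species, Sch\"utz and Zahra \cite{SZ} recently found Riemann
variables and solved the Riemann problem for models with product invariant
measures, working at the level of the macroscopic equations.

In this paper we prove the hydrodynamic limit for the integrable family
introduced in \cite{C16}; see also \cite[Ch.~3]{Zahra}. The family contains
\eqref{two} for all $\alpha,\beta>0$. We add nothing to the dynamics, we use no
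information on the invariant measures, and we identify the limit uniquely. We
know of no earlier proof of this kind, valid beyond shocks, for an exclusion
process whose species cannot be decoupled by merging.

\subsection{The model}

Each site $m\in\Z$ carries a species $\eta(m)\in\{0,\dots,n\}$, with $n\ge1$.
Adjacent particles swap according to
\begin{equation}\label{rates}
i\,j\longrightarrow j\,i\qquad\text{at rate } r_{ij}=a_i-b_j,\qquad i>j .
\end{equation}
The real parameters $a_1,\dots,a_n$ and $b_0,\dots,b_{n-1}$ are only required to
make all these rates positive. We write $r=\max r_{ij}$. The two--TASEP is the
case
\begin{equation}\label{dict}
n=2,\quad(\circ,\ast,\bullet)=(0,1,2),\quad
a_1=\alpha,\quad a_2=1,\quad b_0=0,\quad b_1=1-\beta .
\end{equation}
Other cases are the models of Lam and Williams \cite{LW} ($b_j=0$) and of
Karimipour \cite{Kar} ($a_s=b_s$).

Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$, let
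$\one=(1,\dots,1)$, and let $|\cdot|$ be the $\ell^1$ norm. The height
$H(m,\tau)\in\Z^{n+1}$ at time $\tau$ is defined by $H(0,0)=0$, by
\[
H(m,\tau)-H(m-1,\tau)=e_{\eta_\tau(m)},
\]
and by the rule that a swap at the bond $(m,m+1)$ changes only $H(m)$. We call
this a swap at $m$. We consider a sequence of processes $H^N$, defined on a
common probability space in an arbitrary way, and set
\[
h^N(x,t)=N^{-1}H^N(\lfloor Nx\rfloor,Nt).
\]
Throughout, $\delta>0$ is fixed and the initial profile is a measurable function
\begin{equation}\label{hyp}
\rho^0:\R\to\cD_\delta=\{\rho:\ \one\cdot\rho=1,\ \rho_s\ge\delta\text{ for all }s\},
\qquad h^0(x)=\int_0^x\rho^0 .
\end{equation}

\subsection{Outline and main results}

For each $k\in\{1,\dots,n\}$ we call the species $s<k$ \emph{low} and the species
$s\ge k$ \emph{high}. By the positivity of the rates, the interval
\[
I_k=\Big(\max_{s<k}b_s,\ \min_{s\ge k}a_s\Big)
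\]
is not empty. For $z\in I_k$ we define the vector $w^k(z)$ by
\[
w^k_s(z)=\frac1{b_s-z}<0\quad(s<k),\qquad w^k_s(z)=\frac1{a_s-z}>0\quad(s\ge k).
\]
For $0\le k\le n+1$, let $\cC_k$ be the cone of vectors $\Delta$ with
$\Delta_s\le0$ for $s<k$ and $\Delta_s\ge0$ for $s\ge k$, and let $\cC_k^\circ$
be its interior. For $1\le k\le n$ put
\begin{equation}\label{gk}
g_k(\Delta)=\inf_{z\in I_k}w^k(z)\cdot\Delta\quad\text{if }\Delta\in\cC_k,
\qquad g_k(\Delta)=-\infty\quad\text{otherwise}.
\end{equation}

\begin{thm}[Hydrodynamic limit]\label{main}
Assume \eqref{hyp}.
\begin{enumerate}
\item[(i)] There is exactly one continuous function
$h:\R\times(0,\infty)\to\R^{n+1}$ such that
\begin{equation}\label{HL}
\one\cdot h(x,t)=x,\qquad
\max_{y\in\R}\ g_k\big(h^0(y)-h(x,t)\big)=t\quad(k=1,\dots,n).
\end{equation}
Extended by $h(\cdot,0)=h^0$, it is Lipschitz, and its coordinates are
nondecreasing in $x$.
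\item[(ii)] If $h^N(x,0)\to h^0(x)$ almost surely for each $x$, then almost
surely $h^N\to h$ uniformly on compact subsets of $\R\times[0,\infty)$. The same
statement holds with convergence in probability throughout.
\end{enumerate}
\end{thm}

In particular, with $\rho=\partial_xh$,
\begin{equation}\label{dens}
\frac1N\,\#\{m:\ Nx<m\le Nx',\ \eta^N_{Nt}(m)=s\}\longrightarrow
\int_x^{x'}\rho_s(y,t)\,dy .
\end{equation}
To state the equation satisfied by $\rho$, we define the variables
$z_k(\rho)\in I_k$ and the currents $J(\rho)\in\R^{n+1}$ by
\begin{equation}\label{zJ}
w^k(z_k)\cdot\rho=0,\qquad w^k(z_k)\cdot J=1\quad(k=1,\dots,n),\qquad \one\cdot J=0 .
\end{equation}
Lemma~\ref{zlem} shows that this determines $z_k$ and $J$ on a domain $\cD$
containing the open simplex.

\begin{thm}[Conservation laws]\label{pde}
For each $t>0$, the density $\rho(x,t)=\partial_xh(x,t)$ belongs to $\cD$
wherever it exists. It is a weak solution of
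\begin{equation}\label{cons}
\partial_t\rho+\partial_xJ(\rho)=0,\qquad\rho(\cdot,0)=\rho^0 .
\end{equation}
The function $z_k(x,t)=z_k(\rho(x,t))$ stays between the essential infimum and
the essential supremum of $z_k(\rho^0)$, and
\begin{equation}\label{ole}
z_k(x',t)-z_k(x,t)\le C\,\frac{x'-x}{t}\qquad(x<x'),
\end{equation}
where $C$ depends only on $\delta$ and on the rates.
\end{thm}

For $n=2$, \eqref{dens} and \eqref{cons} are the working hypothesis of
\cite{CZ22,Zahra}.

\paragraph{Remark.}
The initial densities cannot be allowed to vanish without a further microscopic
assumption, as a single impurity may change the macroscopic profile
\cite{Mallick,CZ24}. For example, start \eqref{two} from
$\cdots\bullet\bullet\ast\circ\circ\cdots$. The number of $\bullet$ to the right
of the origin is at most the number of swaps involving $\ast$, which is at most
$(\alpha+\beta)\tau+o(\tau)$. Without the $\ast$ this number is $\tau/4+o(\tau)$
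\cite{Rost}. The two limits differ when $\alpha+\beta<1/4$. Densities may
vanish at positive times, and the theorems cover that case.

\medskip
Several ingredients come from earlier work. The function $g_k$ is the shape
function of an inhomogeneous corner growth model \cite{SK,Emrah}. Random walks
with exponential steps describe the stationary corner growth model \cite{BCS},
and Cator and Pimentel \cite{CP} used their suprema to study a second class
particle. Random walk functionals also solve the backward equation of TASEP
\cite{NQR}. The invariance of our observable under swaps of two low or two high
particles is analogous to Weber's interchangeability of queues \cite{Weber},
which was applied to a single impurity in \cite[Ch.~5]{Zahra} and \cite{CZ24}.
Testing the limit from one side only follows Barron and Jensen \cite{BJ}.
Proving uniqueness for a system of equal maxima through its Jacobian is an idea
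from interpolation theory \cite{dBP}. None of these results is needed in the
proofs.

Section~\ref{sec:curr} constructs the currents. Section~\ref{sec:walk} contains
the probabilistic part of the argument. Section~\ref{sec:var} proves
Theorem~\ref{main}. In Section~\ref{sec:cons} we prove Theorem~\ref{pde} and
solve the Riemann problem.

\section{Currents}\label{sec:curr}

We write $\dot w^k=dw^k/dz$, so that $\dot w^k_s=(w^k_s)^2>0$. Both endpoints of
$I_k$ are nondecreasing in $k$. Since $b_0<z<a_n$ on $I_k$, we have
$|w^k_s(z)|\ge1/r$. Hence, for $\Delta\in\cC_k$ and $f(z)=w^k(z)\cdot\Delta$,
\begin{equation}\label{conv}
f(z)\ge\frac{|\Delta|}{r},\qquad
f''(z)=2\sum_s|\Delta_s|\,|w^k_s(z)|^3\ge\frac{2f(z)}{r^2}\ge\frac{2g_k(\Delta)}{r^2}.
\end{equation}

\subsection{The $z$ variables}

For a probability vector $\rho$, the function $z\mapsto w^k(z)\cdot\rho$ is
strictly increasing. Let $\cD$ be the set of $\rho$ for which it has a zero
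$z_k(\rho)\in I_k$ for every $k$. If all $\rho_s>0$, the function goes from
$-\infty$ to $+\infty$ on $I_k$, so $\rho\in\cD$. Put
\[
\cZ=\{\bfz\in I_1\times\dots\times I_n:\ z_1\le\dots\le z_n\},
\]
and let $M(\bfz)$ be the square matrix with rows $\one,w^1(z_1),\dots,w^n(z_n)$.

\begin{lem}\label{zlem}
The matrix $M(\bfz)$ is invertible for every $\bfz\in\cZ$. The map
$\rho\mapsto\bfz(\rho)$ is a bijection from $\cD$ to $\cZ$. For $0<k<n$, we have
$\rho_k=0$ if and only if $z_k=z_{k+1}$.
\end{lem}

\begin{proof}
Let $\bfz\in\cZ$, $W^k=w^k(z_k)$ and $W^0=W^{n+1}=0$. Define
\[
Q_{ks}=W^{k+1}_s-W^k_s,\qquad0\le k,s\le n .
\]
The columns of $Q$ sum to zero. The off-diagonal entries in rows $0$ and $n$ are
positive. For $0<k<n$ and $s\ne k$, the functions $w^k_s$ and $w^{k+1}_s$ are the
same increasing function. Thus $Q_{ks}>0$ if $z_k<z_{k+1}$, and $Q_{ks}=0$ if
$z_k=z_{k+1}$.

So $Q$ is the Markov matrix of a chain on $\{0,\dots,n\}$ that jumps from $s$ to
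$k$ at rate $Q_{ks}$, and that can reach $0$ from every state. Its kernel is
spanned by a probability vector $\pi$, and $\pi_k=0$ exactly when $z_k=z_{k+1}$.
The equation $Qu=0$ is equivalent to $W^k\cdot u=0$ for all $k$. Since
$\one\cdot\pi=1$, the matrix $M(\bfz)$ is invertible, and $\pi$ is the only
element of $\cD$ with variables $\bfz$.

It remains to check that $\bfz(\rho)\in\cZ$ for $\rho\in\cD$. If $z_k>z_{k+1}$,
then $z_k\in I_{k+1}$ and $w^{k+1}(z_k)\cdot\rho\le w^k(z_k)\cdot\rho=0$. This
gives $z_{k+1}\ge z_k$, a contradiction.
\end{proof}

The solution of \eqref{zJ} is therefore
$J=M(\bfz)^{-1}(0,1,\dots,1)^{\mathsf T}$. We denote by $K_k=z_k(\cD_\delta)$ the
range of $z_k$ on $\cD_\delta$. It is a compact subinterval of $I_k$.

\subsection{The two--TASEP}

With the parameters \eqref{dict}, put $z_\alpha=z_1$ and $z_\beta=1-z_2$. The
equations $w^k(z_k)\cdot\rho=0$ become
\[
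\frac{\rho_\circ}{z_\alpha}+\frac{\rho_\bullet}{z_\alpha-1}+\frac{\rho_\ast}{z_\alpha-\alpha}=0,
\qquad
\frac{\rho_\bullet}{z_\beta}+\frac{\rho_\circ}{z_\beta-1}+\frac{\rho_\ast}{z_\beta-\beta}=0,
\]
and the ordering $z_1\le z_2$ reads $z_\alpha+z_\beta\le1$. Substitution shows
that \eqref{zJ} is solved by
\[
(J_\circ,J_\ast,J_\bullet)=\big(-z_\alpha(1-z_\beta),\ 0,\ z_\beta(1-z_\alpha)\big)
+(z_\alpha-z_\beta)(\rho_\circ,\rho_\ast,\rho_\bullet).
\]
These are the currents of \cite{C08,CZ22}.

\section{A random walk attached to the configuration}\label{sec:walk}

Fix $k$. For $c\in\cC_k^\circ$ define
\[
R^-(c)=\min_{j<k\le i}\frac{r_{ij}}{|c_i|^{-1}+|c_j|^{-1}},\qquad
R^+(c)=\max_{j<k\le i}\frac{r_{ij}}{|c_i|^{-1}+|c_j|^{-1}} .
\]
Since $(a_i-z)+(z-b_j)=r_{ij}$, we have $R^-(w^k(z))=R^+(w^k(z))=1$. This
identity is the reason for the form \eqref{rates} of the rates.

\subsection{Action of the generator}

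Take $0<\eps<\frac12\min_s|c_s|$ and integers $m_-<m_0<m_+$. For a height
configuration $H$ and $m_-\le m\le m_+$, put
\[
\ell(m)=c\cdot H(m)-\eps|m-m_0| .
\]
The increment $\mu_m=\ell(m)-\ell(m-1)$ equals $c_{\eta(m)}+\eps$ for $m\le m_0$
and $c_{\eta(m)}-\eps$ for $m>m_0$. It is positive at high particles and negative
at low ones.

Let $E_m$ be auxiliary independent exponential variables of mean one. Let $S$ be
a walk with steps $S_m-S_{m-1}=\mu_mE_m$ and with mean $\E S_m=\ell(m)$. Our
observable is
\[
\Phi(H)=\E\max_{m_-\le m\le m_+}S_m .
\]
Adding the same centred variable to all the $S_m$ does not change $\Phi$. We may
therefore pin the walk, by setting $S_m=\ell(m)$, at any one point we choose.

Let $H^m$ be the configuration after a swap at $m$, let $\cL$ be the generator,
and put
\[
L=m_+-m_-,\qquad G=\max\ell-\max\{\ell(m_-),\ell(m_+)\}.
\]

\begin{lem}\label{gen}
There is a constant $C$, depending only on $c$ and the rates, such that for
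every $H$:
\begin{enumerate}
\item[(a)] $|\Phi(H)-\max\ell|\le C\sqrt L$.
\item[(b)] $\sum_m|\Phi(H^m)-\Phi(H)|\le C$, where the sum is over the possible
swaps.
\item[(c)] If $G>0$, then
\[
R^-(c)-5r\eps-C\frac{\sqrt L}{G}\le-\cL\Phi(H)\le R^+(c)+5r\eps+C\frac{\sqrt L}{G}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Doob's inequality for $S-\ell$ pinned at $m_-$. For (b) and (c), let
$p_m$ be the probability that $S$ attains its maximum at $m$. The maximiser is
almost surely unique. At an interior point, $p_m$ vanishes unless $\eta(m)$ is
high and $\eta(m+1)$ is low. We call such a point a peak. A swap is possible at
every peak. Swaps outside $[m_-,m_+]$ do not affect $\Phi$, and we go through the
others.

\emph{Interior swaps with $m\neq m_0$.} Pin the walk at $m_-$. The swap exchanges
$\mu_m$ and $\mu_{m+1}$. If we also exchange $E_m$ and $E_{m+1}$, only $S_m$
changes. When the two particles are both high or both low, $S_m$ lies between
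its neighbours before and after the swap. The maximum is then unchanged.

Now let $m$ be a peak. Put $X=|\mu_m|E_m$ and $X'=|\mu_{m+1}|E_{m+1}$. The
variable $T=\min(X,X')$ is exponential with rate
$\gamma_m=|\mu_m|^{-1}+|\mu_{m+1}|^{-1}$, and it is independent of $X-X'$. So it
is independent of $(S_l)_{l\ne m}$. Before the swap,
$S_m=\max(S_{m-1},S_{m+1})+T$. After the swap, $S_m$ is below both neighbours.
The maximum therefore drops by $(T-D)^+$, where
\[
D=\max_{l\ne m}S_l-\max(S_{m-1},S_{m+1})\ge0
\]
is independent of $T$. By lack of memory,
\begin{equation}\label{drop}
\Phi(H)-\Phi(H^m)=\E(T-D)^+=\frac{\mathbb P(T>D)}{\gamma_m}=\frac{p_m}{\gamma_m}.
\end{equation}

\emph{The swap at $m_0$.} The two new mean steps differ from the exchanged old
ones by $2\eps$ each. The conclusions above thus hold up to an error $4\eps$.

\emph{Swaps at $m_\pm$.} Pin the walk at $m_0$. Only the end value $S_{m_\pm}$
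changes, by at most $C$ times an exponential variable. Together with
\eqref{drop} and $\sum p_m\le1$, this proves (b).

Suppose that $G>0$. The value of $S$ at a maximiser of $\ell$, minus an end
value, has variance at most $CL$. Its mean is at least $G$, and at least $G-C$
after a swap at that end. By Chebyshev's inequality, the probability that the
maximum is at an end, before or after such a swap, is at most $CL/G^2$. (This is
trivial for bounded $G$.) By the Cauchy--Schwarz inequality, the swaps at
$m_\pm$ contribute at most $C\sqrt L/G$ to $|\cL\Phi|$. Also
$p_{m_-}+p_{m_+}\le C\sqrt L/G$.

Finally, at a peak with species $i,j$, the number $1/\gamma_m$ is within $\eps$
of $(|c_i|^{-1}+|c_j|^{-1})^{-1}$. Multiplying \eqref{drop} by $r_{ij}$ and
summing over the peaks gives (c).
\end{proof}

\subsection{Euler scaling}

Assume from now on that $h^N(x,0)\to h^0(x)$ almost surely for each $x$.

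\begin{prop}\label{limits}
Almost surely, every subsequence of $(h^N)$ has a further subsequence that
converges uniformly on compact sets, and every limit $h$ has the following
properties.
\begin{enumerate}
\item[(a)] $h(\cdot,0)=h^0$ and $\one\cdot h=x$. Each $h_s$ is nondecreasing in
$x$ and $r$-Lipschitz in $t$.
\item[(b)] Let $k,c,\eps$ be as above, let $x_-<x_0<x_+$, and put
\[
\Psi(t)=\max_{x_-\le x\le x_+}\big(c\cdot h(x,t)-\eps|x-x_0|\big).
\]
If this maximum is not attained at $x_-$ or $x_+$ for any $t\in[t_1,t_2]$, then
\begin{equation}\label{rate}
R^-(c)-5r\eps\le\frac{\Psi(t_1)-\Psi(t_2)}{t_2-t_1}\le R^+(c)+5r\eps .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We have $|h^N(x,t)-h^N(x',t)|\le|x-x'|+1/N$. The swaps at a given bond form a
subset of a Poisson process of rate $r$. By Poisson tail bounds and the
Borel--Cantelli lemma, almost surely, for all rational $x$ and $t<t'$,
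\[
\limsup_N\ \sup_{t\le t''\le t'}|h^N_s(x,t'')-h^N_s(x,t)|\le r(t'-t).
\]
The Arzel\`a--Ascoli argument gives the compactness and (a).

For (b), first take rational $c,\eps,x_0,x_\pm$, and let
$m_0=\lfloor Nx_0\rfloor$ and $m_\pm=\lfloor Nx_\pm\rfloor$. Consider the
martingale
\[
\mathcal M^N_\tau=\Phi(H^N(\tau))-\Phi(H^N(0))-\int_0^\tau\cL\Phi(H^N(\sigma))\,d\sigma .
\]
By Lemma~\ref{gen}(b), its jumps are bounded by $C$ and its predictable quadratic
variation is at most $C\tau$. The Burkholder--Rosenthal inequality gives
$\E\sup_{\tau\le NT}|\mathcal M^N_\tau|^4\le C_TN^2$. Hence
$N^{-1}\sup_{\tau\le NT}|\mathcal M^N_\tau|\to0$ almost surely, simultaneously for
all rational parameters and all $T$.

Along a convergent subsequence, $N^{-1}\Phi(H^N(Nt))\to\Psi(t)$ by
Lemma~\ref{gen}(a). Under the hypothesis of (b), $G/N$ stays bounded away from
zero for $t\in[t_1,t_2]$, so $\sqrt L/G\to0$ uniformly. Lemma~\ref{gen}(c) now
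gives \eqref{rate}. The hypothesis of (b) is open in the parameters and
\eqref{rate} is continuous in them, so the result extends to real parameters.
\end{proof}

We use (b) only through the following consequence.

\begin{lem}\label{touch}
Let $h$ be a limit as above. Let $\Gamma:\R^{n+1}\to\R$ be $C^1$ with
$\nabla\Gamma\in\cC_k^\circ$, and let $q\in\R$. Put $V(x,t)=\Gamma(h(x,t))+qt$
and $c=\nabla\Gamma(h(x_0,t_0))$.
\begin{enumerate}
\item[(a)] If $(x_0,t_0)$ is a local maximum of $V$ on $\{t\ge t_0\}$, then
$q\le R^+(c)$.
\item[(b)] If $t_0>0$ and $(x_0,t_0)$ is a local maximum of $V$ on
$\{t\le t_0\}$, then $q\ge R^-(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a small $\eps>0$. As $h$ is Lipschitz, there is $d>0$ such that
\[
c\cdot h(x,t)\le c\cdot h(x_0,t_0)-q(t-t_0)+\tfrac\eps2\big(|x-x_0|+|t-t_0|\big)
\]
for $|x-x_0|\le d$ and $|t-t_0|\le d$, with $t$ on the relevant side of $t_0$.
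Take $x_\pm=x_0\pm d$. At time $t_0$ the maximum defining $\Psi$ is attained only
at $x_0$. It is therefore not attained at $x_\pm$ for $t$ near $t_0$, and
\[
\Psi(t)\le\Psi(t_0)-q(t-t_0)+\tfrac\eps2|t-t_0| .
\]
Comparing with \eqref{rate} gives $q-\eps/2\le R^+(c)+5r\eps$ in case (a), and
$q+\eps/2\ge R^-(c)-5r\eps$ in case (b). Let $\eps\to0$.
\end{proof}

\section{The variational formula}\label{sec:var}

For $t>0$, we say that $u\in\R^{n+1}$ is \emph{$t$-admissible} if for every
$k\in\{1,\dots,n\}$:
\begin{enumerate}
\item[(A1)] there is $y$ with $g_k(h^0(y)-u)\ge t$;
\item[(A2)] $g_k(h^0(y)-u)\le t$ whenever $h^0(y)-u\in\cC_k^\circ$.
\end{enumerate}
We show in turn that limit points are admissible, that admissibility is
equivalent to the max equations in \eqref{HL}, and that \eqref{HL} has at most
one continuous solution.

\subsection{Limit points are admissible}

\begin{prop}\label{adm}
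Let $h$ be a limit as in Proposition~\ref{limits} and let $\bar t>0$. Then
$u=h(\bar x,\bar t)$ is $\bar t$-admissible.
\end{prop}

\begin{proof}
Fix $k$, and consider the rectangle
$\Omega=[\bar x-B,\bar x+B]\times[0,\bar t]$ with $B=3r\bar t/\delta$. By
\eqref{hyp} and Proposition~\ref{limits}(a), all coordinates of $h-u$ are
positive on the right side of $\Omega$ and negative on its left side. At each
point of the top side they are all nonnegative or all nonpositive.

\emph{Proof of (A1).} The set
\[
\mathcal A=\{c\in\cC_k^\circ:\ |c_i|^{-1}+|c_j|^{-1}\le r_{ij}\text{ for }j<k\le i\}
=\{R^-\ge1\}
\]
is closed and convex, and it contains $w^k(z)+\cC_k$ for every $z\in I_k$. For
$0<\eps<1$ put
\[
\Gamma_\eps(\Delta)=\min_{c\in\mathcal A}\Big(c\cdot\Delta+\frac\eps2\,c\cdot c\Big).
\]
The minimiser is the Euclidean projection of $-\Delta/\eps$ onto $\mathcal A$.
Hence $\Gamma_\eps$ is $C^1$, and its gradient is this minimiser. Moreover
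$\Gamma_\eps(0)\ge0$. As $\eps\downarrow0$, $\Gamma_\eps(\Delta)$ decreases to
$\inf_{\mathcal A}c\cdot\Delta$, which is at most $g_k(\Delta)$. In particular
the limit is $-\infty$ outside $\cC_k$.

Let $V=\Gamma_\eps(h-u)+(1-\eps)(t-\bar t)$. We have $V(\bar x,\bar t)\ge0$. By
monotone convergence and compactness, $V<0$ on the two lateral sides when $\eps$
is small. By Lemma~\ref{touch}(b), the maximum of $V$ over $\Omega$ cannot be at
any other point with $t>0$, since $1-\eps<1\le R^-$. It is therefore attained at
$t=0$, and the compact set
\[
\{y:\ |y-\bar x|\le B,\ \Gamma_\eps(h^0(y)-u)\ge(1-\eps)\bar t\,\}
\]
is not empty. These sets decrease as $\eps\downarrow0$. Any point of their
intersection satisfies (A1).

\emph{Proof of (A2).} Let $\Delta^0=h^0(y)-u\in\cC_k^\circ$. Then
$|y-\bar x|<B$. The function $w^k(z)\cdot\Delta^0$ diverges at both ends of
$I_k$, so it has a minimiser $z^0\in I_k$. Choose $\theta>0$ smaller than the
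distance from $z^0$ to the ends of $I_k$, and put
\[
\omega(v)=\frac1v\quad(v\ge\theta),\qquad
\omega(v)=\frac1\theta+\frac{\theta-v}{\theta^2}+\frac{(\theta-v)^2}{\theta^3}
\quad(v\le\theta).
\]
This function is positive and $C^2$, with $\omega''>0$. It tends to $0$ at
$+\infty$ and to $+\infty$ at $-\infty$. Also $1/\omega(v)\ge v$ for all real
$v$. With $\phi_\eps(v)=\frac12(v+\sqrt{v^2+\eps^2})$, we now define
\[
\Gamma_\eps(\Delta)=\inf_{z\in\R}\Big[\sum_{i\ge k}\phi_\eps(\Delta_i)\,\omega(a_i-z)
+\sum_{j<k}\phi_\eps(-\Delta_j)\,\omega(z-b_j)\Big].
\]
For $\eps>0$ the infimum is attained at a unique nondegenerate critical point
$z$. So $\Gamma_\eps$ is $C^1$, and its gradient $c$ has coordinates
\[
c_i=\phi_\eps'(\Delta_i)\,\omega(a_i-z),\qquad
c_j=-\phi_\eps'(-\Delta_j)\,\omega(z-b_j).
\]
As $0<\phi_\eps'<1$, we have $c\in\cC_k^\circ$ and
$|c_i|^{-1}+|c_j|^{-1}\ge(a_i-z)+(z-b_j)$. Thus $R^+(c)\le1$.

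As $\eps\downarrow0$, $\Gamma_\eps$ decreases to $\Gamma_0$. We have
$\Gamma_0(\Delta^0)=g_k(\Delta^0)$, because $z^0$ is still a critical point of
the convex function in brackets. If all coordinates of $\Delta$ are nonnegative,
or all are nonpositive, then $\Gamma_0(\Delta)=0$, as is seen by sending $z$ to
$-\infty$ or $+\infty$. By Dini's theorem, $\Gamma_\eps(h-u)\to0$ uniformly on
the top and lateral sides of $\Omega$.

Let $q>1$. By Lemma~\ref{touch}(a), the maximum of
$\Gamma_\eps(h-u)+q(t-\bar t)$ over $\Omega$ is attained on these three sides.
Evaluating this function at $(y,0)$ and letting $\eps\downarrow0$ gives
$g_k(\Delta^0)\le q\bar t$. Let $q\downarrow1$.
\end{proof}

\subsection{Contact points}

The rest of the argument is deterministic. From here on, $C$ denotes constants
that depend only on $\delta$ and the rates.

Let $u$ be $t$-admissible, and define $Y_s$ by $h^0_s(Y_s)=u_s$. Condition (A1)
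forces $Y_0\ge Y_1\ge\dots\ge Y_n$, and then
\begin{equation}\label{sector}
h^0(y)-u\in\cC_k\iff Y_k\le y\le Y_{k-1}\qquad(1\le k\le n).
\end{equation}
For every $y\notin\{Y_0,\dots,Y_n\}$, the vector $h^0(y)-u$ lies in $\cC_m^\circ$
for some $0\le m\le n+1$. We call a point $y$ satisfying (A1) a
\emph{$k$-contact} of $u$. It plays the role of the foot of a characteristic.

\begin{lem}\label{contact}
Let $y$ be a $k$-contact of a $t$-admissible vector $u$. Put $\Delta=h^0(y)-u$
and $f(\zeta)=w^k(\zeta)\cdot\Delta$.
\begin{enumerate}
\item[(a)] The function $f$ has a unique minimiser $z\in I_k$. It satisfies
$w^k(z)\cdot\Delta=t$ and $\dot w^k(z)\cdot\Delta=0$.
\item[(b)] Let $\rho^\pm$ be any limit points of
$\pm(h^0(y\pm\eps)-h^0(y))/\eps$ as $\eps\downarrow0$. Then
$z_k(\rho^-)\le z\le z_k(\rho^+)$. In particular $z\in K_k$.
\item[(c)] If $u'$ is $t'$-admissible, $y'\in\R$ and $\Delta'=h^0(y')-u'$, then
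\begin{equation}\label{key}
w^k(z)\cdot\Delta'\le t'+C\,\frac{|\Delta'-\Delta|^2}{t'} .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: $f$ has a critical point.} By \eqref{conv}, $f$ is strictly
convex. If it has no critical point, it is strictly monotone and $f>t$ on $I_k$.
Suppose that it is decreasing. The increasing case is symmetric, with $y-\eps$ in
place of $y+\eps$.

Some low coordinate of $\Delta$ is then negative. So for all small $\eps>0$, the
vector $\Delta^\eps=h^0(y+\eps)-u$ lies in a fixed $\cC_m^\circ$ with
$1\le m\le k$. We have $\Delta_s<0$ for $s<m$ and $\Delta_s=0$ for $m\le s<k$.
Hence $f$ extends to a convex function on $(\inf I_m,\sup I_k)$, equal to
$w^m\cdot\Delta$ on $I_m$. This extension is still decreasing and larger than
$t$.

Choose $z^*\in I_m$ such that $w^m(z^*)\cdot\rho\ge1$ for all
$\rho\in\cD_\delta$. Note that $\Delta^\eps-\Delta\in\eps\cD_\delta$. With
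$A=1/\min_{s<m}|\Delta_s|$, we obtain for $\zeta\in I_m$
\[
w^m(\zeta)\cdot\Delta^\eps\ge t+\eps\quad(\zeta\ge z^*),\qquad
w^m(\zeta)\cdot\Delta^\eps\ge(1-A\eps)f(z^*)\quad(\zeta\le z^*).
\]
So $g_m(\Delta^\eps)>t$ for small $\eps$, contrary to (A2). Let $z$ be the
critical point of $f$.

\emph{Step 2: \eqref{key} holds with a constant depending on $z$.} By continuity
in $y'$, we may assume that $\Delta'\in\cC_m^\circ$ for some $0\le m\le n+1$. Let
$\Delta''$ be obtained from $\Delta'$ by replacing with zero the coordinates that
have the wrong sign for $\cC_k$. Put $F(\zeta)=w^k(\zeta)\cdot\Delta''$. Then
$|\Delta''-\Delta|\le|\Delta'-\Delta|$, and since $f'(z)=0$,
\[
w^k(z)\cdot\Delta'\le F(z),\qquad
|F'(z)|\le\max_s w^k_s(z)^2\,|\Delta'-\Delta| .
\]
It is therefore enough to show that
\begin{equation}\label{Fbound}
F(z)\le t'+\frac{r^2F'(z)^2}{4t'} .
\end{equation}

If $m=0$ or $m=n+1$, the nonzero coordinates of $\Delta''$ have a common sign.
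Then $F(z)\le r|F'(z)|$, and \eqref{Fbound} follows from the
arithmetic--geometric mean inequality.

If $1\le m\le n$, only the species $s<\min(k,m)$ and $s\ge\max(k,m)$ appear in
$F$. Thus $F(\zeta)=\sum_s|\Delta''_s|/d_s(\zeta)$, where $d_s(\zeta)$ is
$\zeta-b_s$ or $a_s-\zeta$. For these species, $0<d_s\le r$ on the smallest
interval containing $I_k$ and $I_m$. On $I_m$ we have $F\le w^m\cdot\Delta'$, so
(A2) gives $\inf F\le t'$ on that interval. On the other hand,
\[
F(\zeta)-F(z)-F'(z)(\zeta-z)=(\zeta-z)^2\sum_s\frac{|\Delta''_s|}{d_s(z)^2d_s(\zeta)}
\ge\frac{F(z)}{r^2}(\zeta-z)^2 .
\]
If $F(z)>t'$, minimising over $\zeta$ gives
$t'\ge F(z)-r^2F'(z)^2/(4F(z))$, which implies \eqref{Fbound}. If $F(z)\le t'$,
then \eqref{Fbound} is immediate.

\emph{Step 3.} Take $u'=u$ and $t'=t$ in Step 2. The choice $y'=y$ gives
$f(z)\le t$, which proves (a). The choice $y'=y\pm\eps$ gives
\[
w^k(z)\cdot\big(h^0(y\pm\eps)-h^0(y)\big)\le O(\eps^2).
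\]
Hence $w^k(z)\cdot\rho^+\le0\le w^k(z)\cdot\rho^-$. Since
$\rho^\pm\in\cD_\delta$, this proves (b). As $K_k$ is compact, the constant in
Step 2 is uniform, which proves (c).
\end{proof}

By (a), a vector $u$ is $t$-admissible if and only if $\max_yg_k(h^0(y)-u)=t$
for all $k$. From now on we also use the word contact for the pair $(y,z)$. If
$\one\cdot u=x$, then $\one\cdot\Delta=y-x$, and \eqref{conv} gives
\begin{equation}\label{speed}
|y-x|\le|\Delta|\le rt .
\end{equation}

\subsection{Uniqueness}

\begin{lem}\label{gap}
There is $\kappa>0$, depending only on $\delta$ and the rates, with the following
property. If $u$ and $u'$ are $t$-admissible and $\one\cdot u=\one\cdot u'$, then
either $u=u'$ or $|u-u'|\ge\kappa t$.
\end{lem}

\begin{proof}
Put $e=u-u'$. For each $k$, choose $k$-contacts $(y_k,z_k)$ of $u$ and
$(y_k',z_k')$ of $u'$. Apply \eqref{key} to the first contact with $y'=y_k$, and
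then with the roles of $u$ and $u'$ exchanged. This gives
\[
w^k(z_k)\cdot e\le C|e|^2/t,\qquad w^k(z_k')\cdot e\ge-C|e|^2/t .
\]
So there is $\zeta_k\in K_k$, between $z_k$ and $z_k'$, with
$|w^k(\zeta_k)\cdot e|\le C|e|^2/t$. Since $\one\cdot e=0$,
\begin{equation}\label{Me}
|M(\zeta)e|\le C|e|^2/t .
\end{equation}

We claim that the $\zeta_k$ are almost ordered:
\begin{equation}\label{order}
\zeta_k\le\zeta_{k+1}+C|e|/t .
\end{equation}
Let $v,v'\in\{u,u'\}$. Let $(y,z)$ be a $k$-contact of $v$ and $(y',z')$ a
$(k+1)$-contact of $v'$. It suffices to show that $z\le z'+C|e|/t$. Put
$\Delta=h^0(y)-v$ and $\Delta'=h^0(y')-v'$. From $\Delta_k\ge0\ge\Delta'_k$ and
\eqref{hyp}, we get $y'-y\le|e|/\delta$. Hence $\Delta'_s\le\Delta_s+C|e|$ for all
$s$. If $z>z'$, then $z\in I_{k+1}$, and \eqref{conv} gives
\[
\frac{2t}{r^2}(z-z')\le\dot w^{k+1}(z)\cdot\Delta'
\le\sum_{s\ne k}\dot w^k_s(z)\Delta'_s
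\le\dot w^k(z)\cdot\Delta+C|e|=C|e| .
\]
This proves \eqref{order}.

By Lemma~\ref{zlem} and compactness, there is $\kappa_0>0$ such that $M(\zeta)$
has a uniformly bounded inverse on the set of $\zeta\in K_1\times\dots\times K_n$
with $\zeta_k\le\zeta_{k+1}+\kappa_0$ for all $k$. If $|e|/t$ is small,
\eqref{order} places $\zeta$ in this set. Then \eqref{Me} gives
$|e|\le C|e|^2/t$, and so $e=0$ when $|e|/t$ is small enough.
\end{proof}

\begin{prop}\label{unique}
The system \eqref{HL} has at most one continuous solution on
$\R\times(0,\infty)$.
\end{prop}

\begin{proof}
Let $h$ and $h'$ be two continuous solutions. By Lemma~\ref{gap}, the continuous
function $|h-h'|/t$ takes its values in $\{0\}\cup[\kappa,\infty)$. The
half-plane is connected, so it is enough to find one point where this function is
less than $\kappa$.

Let $x_0$ be a point where $h^0$ has a derivative $\rho\in\cD_\delta$. Let
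$(y_k,z_k)$ be a $k$-contact of $h(x_0,t)$, and let $t\downarrow0$. By
\eqref{speed}, $y_k-x_0=O(t)$. For fixed $\theta\in\R$, apply \eqref{key} with
$u'=u$ and $y'=y_k+\theta t$. This gives
\[
\theta\,w^k(z_k)\cdot\rho\le C\theta^2+o(1).
\]
As $\theta$ is arbitrary, $w^k(z_k)\cdot\rho\to0$, and so $z_k\to z_k(\rho)$.
Lemma~\ref{contact}(a) then gives
\[
t=w^k(z_k)\cdot\big(h^0(y_k)-h(x_0,t)\big)
=w^k(z_k)\cdot\big(h^0(x_0)-h(x_0,t)\big)+o(t).
\]
We also have $\one\cdot(h^0(x_0)-h(x_0,t))=0$. Since $M(\bfz(\rho))$ is
invertible,
\[
h(x_0,t)=h^0(x_0)-tJ(\rho)+o(t).
\]
The same expansion holds for $h'$, so $|h-h'|/t\to0$ at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the initial heights converge almost surely. By
Propositions~\ref{limits} and \ref{adm} and Lemma~\ref{contact}(a), almost surely
every limit point of $(h^N)$ is a Lipschitz solution of \eqref{HL}. By
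Proposition~\ref{unique} there is only one such solution, so the whole sequence
converges to it.

To obtain the existence statement in (i), choose the initial species
independently, with law $N\int_{(m-1)/N}^{m/N}\rho^0$ at site $m$. The initial
heights then converge almost surely by Hoeffding's inequality.

If the initial heights converge only in probability, every subsequence has a
further subsequence along which they converge almost surely at all rational
points, and hence at all points. The almost sure statement applies along that
subsequence. This gives convergence in probability.
\end{proof}

\section{Conservation laws}\label{sec:cons}

\subsection{Weak solution and shocks}

\begin{lem}\label{mono}
Let $t>0$ and $x<x'$. Let $(y,z)$ and $(y',z')$ be $k$-contacts of $h(x,t)$ and
$h(x',t)$. Then $y\le y'$ and $z'-z\le C(x'-x)/t$.
\end{lem}

\begin{proof}
Write $w=w^k$, $\Delta=h^0(y)-h(x,t)$ and $\Delta'=h^0(y')-h(x',t)$. Put
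$A=h^0(y)-h^0(y')$ and $B=h(x',t)-h(x,t)$, so that $\Delta'=\Delta-A-B$. We have
$B\ge0$ and $|B|=x'-x$.

Suppose that $y'<y$, so that $A>0$. The vectors $\Delta-A$ and $\Delta-B$ lie
coordinatewise between $\Delta'$ and $\Delta$, and hence in $\cC_k$. By
\eqref{HL}, $g_k$ is at most $t$ at both. Since $\dot w>0$, we have $z<z'$, and
the functions $w\cdot(\Delta-A)$ and $w\cdot(\Delta-B)$ have minimisers
$\zeta_A,\zeta_B\in[z,z']$. If $\zeta_A\le\zeta_B$, then
\begin{align*}
2t&\ge w(\zeta_A)\cdot(\Delta-A)+w(\zeta_B)\cdot(\Delta-B)\\
&=w(\zeta_A)\cdot\Delta+w(\zeta_B)\cdot\Delta'+\big(w(\zeta_B)-w(\zeta_A)\big)\cdot A\ \ge\ 2t .
\end{align*}
Equality forces $\zeta_A=z$, $\zeta_B=z'$ and $\zeta_A=\zeta_B$, which
contradicts $z<z'$. If $\zeta_B\le\zeta_A$, exchange the roles of $A$ and $B$.

So $y\le y'$. It follows that $\Delta'\ge\Delta-B$ and
$\dot w(z)\cdot\Delta'\ge-C(x'-x)$. If $z'>z$, then \eqref{conv} gives
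\[
0=\dot w(z')\cdot\Delta'\ge-C(x'-x)+\frac{2t}{r^2}(z'-z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pde}]
Let $(y,z)$ be a $k$-contact of $h(x,t)$. Apply \eqref{key} with $y'=y$ and
$u'=h(x',t')$. As $h$ is Lipschitz, for $(x',t')$ near $(x,t)$ we get
\[
w^k(z)\cdot\big(h(x',t')-h(x,t)\big)+(t'-t)\ge-O\big(|x'-x|^2+|t'-t|^2\big).
\]
Wherever $\rho=\partial_xh$ exists, this implies $w^k(z)\cdot\rho=0$. Since $k$
is arbitrary, $\rho\in\cD$, and $z=z_k(\rho)$. Wherever $\partial_th$ exists, it
implies $w^k(z)\cdot\partial_th=-1$. Also $\one\cdot\partial_th=0$. By
\eqref{zJ}, $\partial_th=-J(\rho)$ almost everywhere. Together with
$h(\cdot,0)=h^0$, this is the weak form of \eqref{cons}.

The sets $\{\rho\in\cD_\delta:z_k(\rho)\le\zeta\}$ and
$\{\rho\in\cD_\delta:z_k(\rho)\ge\zeta\}$ are closed and convex, because they are
defined by the sign of $w^k(\zeta)\cdot\rho$. The bounds on $z_k(x,t)$ therefore
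follow from Lemma~\ref{contact}(b). Inequality \eqref{ole} is
Lemma~\ref{mono}.
\end{proof}

By \eqref{ole}, each $z_k(\cdot,t)$ has locally bounded variation for $t>0$, and
it can only jump downwards. For the two--TASEP this says that $z_\alpha$
decreases and $z_\beta$ increases across a shock. This is the admissibility rule
that \cite{CZ22} derives from Liu's criterion. Inequalities of the form
\eqref{ole} are the entropy conditions in the uniqueness theory of Bressan and
Goatin \cite{BG} for Temple systems.

\subsection{Riemann variables}

For $\rho\in\cD$ put
\[
\lambda_k(\rho)=\frac{\dot w^k(z_k)\cdot J(\rho)}{\dot w^k(z_k)\cdot\rho}.
\]

\begin{prop}
In the open simplex, \eqref{cons} is a strictly hyperbolic system of Temple
class. Its Riemann variables are the $z_k$, and its characteristic speeds are
$\lambda_1<\dots<\lambda_n$.
\end{prop}

\begin{proof}
Differentiating \eqref{zJ} gives
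\[
w^k\cdot d\rho=-(\dot w^k\cdot\rho)\,dz_k,\qquad
w^k\cdot dJ=-(\dot w^k\cdot J)\,dz_k .
\]
Smooth solutions therefore satisfy
$\partial_tz_k+\lambda_k\partial_xz_k=0$. The level sets of $z_k$ are pieces of
the hyperplanes $w^k(z)\cdot\rho=0$, which is the Temple property.

To order the speeds, apply Theorem~\ref{pde} to a constant profile $\rho$. It
gives $h=x\rho-tJ$. At $(x,t)=(0,1)$ we have $\Delta=y\rho+J$, so
Lemma~\ref{contact}(a) shows that the $k$-contact is $y=-\lambda_k$. By
\eqref{sector}, $\lambda_k\le\lambda_{k+1}$. In case of equality, the same
$\Delta$ lies in $\cC_k\cap\cC_{k+1}$, so $\Delta_k=0$. The functions
$w^k\cdot\Delta$ and $w^{k+1}\cdot\Delta$ are then restrictions of one strictly
convex function, whence $z_k=z_{k+1}$. Lemma~\ref{zlem} excludes this in the open
simplex.
\end{proof}

\subsection{Riemann's problem}

\begin{coro}
Let $\rho^0=\rho^L$ for $x<0$ and $\rho^0=\rho^R$ for $x>0$, with all densities
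positive. Then $\rho$ depends only on $\xi=x/t$. There are numbers
$\xi_k^-\le\xi_k^+$, each nondecreasing in $k$, such that $z_k=z_k^L$ for
$\xi<\xi_k^-$ and $z_k=z_k^R$ for $\xi>\xi_k^+$. Moreover:
\begin{enumerate}
\item[(a)] If $z_k^L\ge z_k^R$, then $\xi_k^-=\xi_k^+$. The $k$-th wave is a
shock, or is absent.
\item[(b)] If $z_k^L<z_k^R$, then $z_k$ is continuous. It is strictly increasing
on $(\xi_k^-,\xi_k^+)$, where $\lambda_k(\rho)=\xi$ almost everywhere. The $k$-th
wave is a fan.
\item[(c)] Where the fans $k$ and $k+1$ overlap, $z_k=z_{k+1}$ and $\rho_k=0$.
\end{enumerate}
\end{coro}

\begin{proof}
Both $h^0$ and $g_k$ are positively homogeneous of degree one. By uniqueness, so
is $h$. We therefore work at $t=1$.

By Lemma~\ref{mono} and \eqref{speed}, there are finite $\xi_k^-\le\xi_k^+$ such
that the $k$-contacts of $h(\xi,1)$ are negative for $\xi<\xi_k^-$, zero for
$\xi_k^-<\xi<\xi_k^+$, and positive for $\xi>\xi_k^+$. By \eqref{sector}, these
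thresholds are nondecreasing in $k$. In the three regions,
Lemma~\ref{contact}(b) gives respectively $z_k=z_k^L$, $z_k^L\le z_k\le z_k^R$
and $z_k=z_k^R$.

In the middle region, $z_k$ is the root of $\dot w^k(z)\cdot h(\xi,1)=0$. This
root is continuous and strictly increasing in $\xi$. So the middle region is
empty unless $z_k^L<z_k^R$, which proves (a). If $z_k^L<z_k^R$, then $z_k$ is
nondecreasing on the whole line, and \eqref{ole} makes it continuous. By
homogeneity, $h(\xi,1)=\xi\rho-J(\rho)$ almost everywhere, so the equation for
the root reads $\lambda_k=\xi$. This proves (b).

On an overlap, $-h(\xi,1)\in\cC_k\cap\cC_{k+1}$, so $h_k$ vanishes there. Hence
$\rho_k=0$, and $z_k=z_{k+1}$ by Lemma~\ref{zlem}.
\end{proof}

For $n=2$ these are the four combinations of shocks and fans listed in
\cite{CZ22}. Case (c) is their TASEP-like fan, from which the $\ast$--particles
are expelled. Strict hyperbolicity fails in that fan, and Theorem~\ref{main}
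still applies.

\section{Conclusion}\label{sec:concl}

We have shown that the multi-species TASEP with rates $a_i-b_j$ has a
deterministic Euler limit for all times, given by \eqref{HL}. The currents and
the entropy condition both follow from the one-step identity \eqref{drop}.

The proof also bears on a question raised in \cite{CZ22}, namely whether the
Temple property is related to integrability. Lemma~\ref{gen} holds for any
positive rates $r_{ij}$, $i>j$. Its upper and lower bounds coincide when
$r_{ij}$ is proportional to $|c_i|^{-1}+|c_j|^{-1}$ across the cut. The
integrable rates \eqref{rates} provide a one-parameter family of such vectors $c$
for each $k$, and these are the normals to the level hyperplanes of $z_k$.

Some questions remain open. We prove convergence of the heights, but not local
equilibrium, and we give no rate of convergence. Initial profiles with vanishing
densities require a formula that records which species are microscopically
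present. Finally, extending the method to systems with reservoirs would be a
natural route to the selection principle proposed in \cite{CZ23}.

\end{document}
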